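\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{times}
\usepackage[margin=1.25in]{geometry}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newtheoremstyle{dotless}{}{}{}{}{\bfseries}{}{ }{}
\theoremstyle{dotless}
\newtheorem*{repthm}{Theorem}
\newtheorem*{repcor}{Corollary}

\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\EL}{\mathcal{EL}}
\newcommand{\RR}{\mathcal{R}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\co}{\colon\thinspace}
\newcommand{\bX}{\partial_{\infty}X}
\newcommand{\norm}[1]{\lVert #1\rVert}

\begin{document}
\title[The Boundary at Infinity of Teichm\"uller Space]{The Boundary at Infinity of Teichm\"uller Space: Ending Laminations and Spherical Polytopes}
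\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We classify the infinite geodesic rays of Teichm\"uller space with the Weil-Petersson metric, for every surface of finite type. Brock-Masur-Minsky showed that a recurrent ray is determined by its ending lamination, and pointed out that a general ray is not. We prove that the asymptote classes of rays with a given filling ending lamination form a convex spherical polytope. Its dimension is less than the rank of Teichm\"uller space, and it is cut out of an orthant by inequalities of the form $u_j\geq b_{ij}u_i$. Every polytope of this form occurs on some surface. As a consequence we determine the Tits boundary: it is a complex of such polytopes, with one cell for each support of a measured lamination without closed leaves. The boundary was previously described by Brock-Masur for surfaces of complexity at most three. The proof takes place in the asymptotic cone, where a comparison principle for geodesics shows that the rays with a common ending lamination form a distributive lattice.
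\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}\label{sec:intro}

The boundary at infinity of a non-positively curved space, with its Tits metric, records how flat and hyperbolic behavior are mixed in the space. It is a round sphere for Euclidean space, a discrete set for hyperbolic space, and a spherical building for a symmetric space of higher rank. In this paper we determine it for the Weil-Petersson metric on Teichm\"uller space. The answer is a complex of convex spherical polytopes indexed by geodesic laminations.

Let $S=S_{g,n}$ have complexity $\xi(S)=3g-3+n\geq1$, and let $X=\overline{\T}(S)$ be the Weil-Petersson completion of its Teichm\"uller space. This is a CAT(0) space \cite{wolpertcat,yamada}, quasi-isometric to the pants graph \cite{brock}. Much is known about its quasi-isometry type, largely through its asymptotic cones. It is hyperbolic when $\xi(S)\leq2$ \cite{behrstock,brockfarb}, relatively hyperbolic when $\xi(S)=3$, and thick otherwise \cite{brockmasur}. Its rank is $\nu(S)=\lfloor(\xi(S)+1)/2\rfloor$ \cite{behrstockminsky}, and with finitely many exceptions it is quasi-isometrically rigid \cite{bowditchwp}. Sultan \cite{sultan} described how the flat parts of an asymptotic cone fit together in terms of a complex $\mathbb S(S)$ of separating multicurves, and used this to complete the classification of Teichm\"uller spaces by order of thickness.

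These results do not identify the geodesics of $X$. For that purpose Brock-Masur-Minsky \cite{bmm1} attached an \emph{ending lamination} to each ray and asked to what extent laminations parametrize rays. They proved that a ray which recurs to a compact part of moduli space is determined up to asymptote class by its ending lamination. They also reported examples, due to Brock, of distinct rays with the same filling ending lamination. Brock-Masur \cite{brockmasur} described the whole boundary $\bX$ when $\xi(S)\leq3$, and special families of geodesics were analyzed in \cite{bmm2,brockmodami,minskymodami,modami}. For thick Teichm\"uller spaces, the structure of the set of rays with a given ending lamination has remained unknown.

Call a geodesic lamination \emph{irrational} if it is the support of a nonzero measured lamination without closed leaves. Deleting the closed leaves from the ending lamination of an infinite ray leaves an irrational lamination $\lambda(\zeta)$ which depends only on the endpoint $\zeta\in\bX$ of the ray; see Section~\ref{subsec:lamination}. Put
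$$\Pi(\lambda)=\{\zeta\in\bX \mid \lambda(\zeta)\subseteq\lambda\}.$$
If $\lambda$ fills $S$, this is the set of asymptote classes of rays with ending lamination $\lambda$. Our main result is an ending lamination theorem with no hypothesis on the ray or on the surface.

\begin{repthm}\textbf{\ref{thm:main}.}
\emph{For every irrational lamination $\lambda$ on $S$ there are an integer $k$ with $1\leq k\leq\nu(S)$ and numbers $b_{ij}\geq0$ such that $\Pi(\lambda)$, with the Tits metric, is isometric to}
\begin{equation}\label{eq:polytope}
\{u\in\mathbf S^{k-1}\mid u_i\geq0\text{ for all }i,\quad u_j\geq b_{ij}u_i\text{ for all }i\neq j\},
\end{equation}
\emph{and this convex polytope has dimension $k-1$.}
\end{repthm}

Here $\mathbf S^{k-1}\subset\R^k$ is the unit sphere. Thus an infinite ray from a given point is determined by its ending lamination and at most $\nu(S)-1$ real numbers. One may think of $u_1,\dots,u_k$ as the speeds of the ray in $k$ disjoint subsurfaces, which themselves change as the ray proceeds. The inequality $u_j\geq b_{ij}u_i$ says that progress in the $i$th subsurface repeatedly has to wait for progress in the $j$th. The polytopes assemble to give the entire Tits boundary.

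\begin{repthm}\textbf{\ref{thm:tits}.}
\emph{The polytopes $\Pi(\lambda)$ cover $\bX$. If $\lambda$ has components $\lambda_1,\dots,\lambda_m$, then $\Pi(\lambda)$ is the spherical join $\Pi(\lambda_1)*\dots*\Pi(\lambda_m)$. Two polytopes meet in the face corresponding to the common components of their laminations, and the Tits metric is the path metric of the resulting piecewise spherical complex.}
\end{repthm}

The next corollary is a counterpart at infinity of Sultan's description of the pieces of the asymptotic cone. Following \cite{sultan}, a connected essential subsurface of positive complexity is \emph{nonseparating} if it is disjoint from no other such subsurface. In particular $S$ itself is nonseparating.

\begin{repcor}\textbf{\ref{cor:components}.}
\emph{The Tits components of $\bX$ are the polytopes $\Pi(\lambda)$ for which $\lambda$ fills a nonseparating subsurface, together with one further component for each connected component of $\mathbb S(S)$.}
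\end{repcor}

We also show that, in the cone topology, collapsing the polytopes of filling laminations yields the Gromov boundary of the curve complex (Corollary~\ref{cor:proper}). Finally, the list of polytopes in Theorem~\ref{thm:main} cannot be shortened.

\begin{repthm}\textbf{\ref{thm:realization}.}
\emph{Let $k\geq2$. Every $(k-1)$--dimensional polytope of the form \eqref{eq:polytope} is isometric to $\Pi(\lambda)$ for some minimal filling lamination $\lambda$ on $S_{k,1}$.}
\end{repthm}

For example, on $S_{2,1}$ arcs of every length in $(0,\pi/2]$ occur. We do not give a formula for $k$ or the $b_{ij}$ in terms of a general lamination $\lambda$.

Teichm\"uller rays from a point with a given vertical lamination are parametrized by the simplex of projective transverse measures. The polytope $\Pi(\lambda)$ plays the role of this simplex but is a different object: the recurrent rays of Brock-Modami \cite{brockmodami} show that it can be a point when the simplex is not. That $\Pi(\lambda)$ is nonempty for filling $\lambda$ is already in \cite[Lemma 2.12]{brockmodami}. The closest precedent we know for Theorem~\ref{thm:main} is the theorem of Croke-Kleiner \cite{crokekleiner} that, in the universal cover of a non-positively curved graph manifold, the rays with a given infinite itinerary form a point or a Tits interval. For CAT(0) cube complexes, convex subsets of the Tits boundary attached to points of the Roller boundary are studied in \cite{ffh}. In logarithmic coordinates the sets \eqref{eq:polytope} are, when bounded, the polytropes of tropical geometry \cite{joswigkulas}.

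The central step in the proof is to show that two rays $r,r'$ with the same filling lamination have a ``maximum'' and a ``minimum'' which are again rays. The maximum should be, at each time and in each subsurface, as far along as the faster of $r$ and $r'$. This prescription makes sense because geodesics do not backtrack in subsurfaces. That property is due to Rafi \cite{rafi} for Teichm\"uller geodesics, and appears in \cite{bmm2,modami} for Weil-Petersson geodesics with restricted end invariants. Section~\ref{sec:monotone} proves the version we need.

The prescription produces a point in each asymptotic cone, but such a point need not come from a ray: a slow spiral in the plane looks straight in every asymptotic cone. Errors must therefore be summable over dyadic scales. Section~\ref{sec:hulls} provides this control. We prove a Pythagorean theorem and an obtuse angle inequality for $X$, both with bounded additive error. From them we deduce a comparison principle: if one geodesic ends ahead of another with the same origin, then it is ahead at distance $t$ from the origin up to an error $O(t^{5/6})$, regardless of their lengths. In Section~\ref{sec:elt} we conclude that the rays form a distributive lattice, and we construct the coordinates $u_i$ as lattice homomorphisms. Section~\ref{sec:examples} contains the examples.

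\section{Preliminaries}\label{sec:prelim}

Unless we say otherwise, constants, including those implicit in $O(\cdot)$, depend only on $S$. We write $N_R(\cdot)$ for a closed $R$--neighborhood and $|\cdot|$ for the Euclidean norm.

\subsection{Curves, domains and laminations}
Surfaces are connected and orientable, and curves and subsurfaces are essential and taken up to isotopy. A \emph{domain} is a connected subsurface of complexity at least one. Thus $S$ is a domain, while annuli and pairs of pants are not. Two distinct domains are nested, are disjoint, or \emph{overlap}. The largest number of pairwise disjoint domains is $\nu=\nu(S)$. A multicurve \emph{cuts} a domain $Y$ if it cannot be isotoped off $Y$.

A family of domains \emph{fills} the smallest union of pairwise disjoint domains which contains all its members. A domain disjoint from every member is disjoint from this union. If one such union is properly contained in another, the sum of the complexities of its components is smaller.

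The curve graph $\CC(Y)$ of a domain is $\delta$--hyperbolic \cite{mm1}. Its Gromov boundary is the space $\EL(Y)$ of minimal laminations filling $Y$ \cite{klarreich}. An irrational lamination is the same thing as a union $\lambda_1\cup\dots\cup\lambda_m$ with $m\geq1$ and $\lambda_i\in\EL(V_i)$, for pairwise disjoint domains $V_i$.

\subsection{The Weil-Petersson metric}
The points of $X=X(S)$ are marked hyperbolic surfaces with nodes \cite{masur}. For a multicurve $\sigma$, let $X_\sigma$ be the closed stratum on which every curve of $\sigma$ is a node. A point is \emph{$\epsilon$--thick} if it has distance at least $\epsilon$ from $X_\alpha$ for every curve $\alpha$.

\begin{thm}[\cite{dw,masur,wolpertnielsen,wolpertcat,wolpertlength,yamada}]\label{thm:wp} The space $X$ has the following properties.
\begin{enumerate}
\item[W1:] $X$ is a complete CAT(0) space on which the mapping class group acts by isometries with compact quotient. The open dense subset $\T(S)$ is convex and has negative sectional curvature.
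\item[W2:] $X_\sigma$ is closed and convex. It is isometric to the $\ell^2$ product of the spaces $X(V)$, over the domains $V$ which are components of $S\setminus\sigma$.
\item[W3:] The length functions $\ell_\alpha\co X\to[0,\infty]$ are convex, and strictly convex on $\T(S)$. We have $d(x,X_\sigma)^2=O(\sum_{\alpha\in\sigma}\ell_\alpha(x))$. For all $L,\epsilon>0$ there is $\eta>0$ such that $\ell_\alpha(x)\leq L$ and $d(x,y)\leq\eta$ imply $|\ell_\alpha(x)-\ell_\alpha(y)|\leq\epsilon$.
\item[W4:] For every $L$ there is $\epsilon>0$ such that a geodesic of length at most $L$ either contains an $\epsilon$--thick point or lies in $N_1(X_\alpha)$ for some curve $\alpha$.
\end{enumerate}
\end{thm}

The last assertion of [W3] holds because the gradient of $\ell_\alpha$ is bounded in terms of $\ell_\alpha$ \cite{wolpertlength}. Property [W4] comes from Wolpert's Geodesic Limit Theorem \cite{wolpertcat}; see also \cite[Theorem 2.13]{brockmodami}. By that theorem, a sequence of geodesics of a fixed length has a subsequence with the following behavior. After applying mapping classes, and inserting multitwists at finitely many times, it converges to a piecewise geodesic whose open pieces all lie in the open stratum of a single multicurve $\tau$. The multitwists fix each curve of $\tau$. If $\tau$ is empty, the geodesics contain uniformly thick points. Otherwise they approach the corresponding strata uniformly.

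\subsection{Tits boundaries and asymptotic cones}
See \cite[Chapter II.9]{bh} for the Tits metric. Fix a base point $o\in X$. A \emph{ray} is a geodesic $r\co[0,\infty)\to X$ of constant speed $|r|\geq0$. The rays from $o$, with the metric
$$d(r,r')=\lim_{t\to\infty}d(r(t),r'(t))/t,$$
form the \emph{Tits cone}. It is the Euclidean cone over the Tits boundary, and is a complete CAT(0) space. Its vertex is the constant ray $0$, and $ar$ denotes the ray $t\mapsto r(at)$.

Fix a non-principal ultrafilter $\omega$ on $\N$, and let $X_\omega=\lim_\omega(X,o,d/n)$ be the asymptotic cone. It is CAT(0), so each of its geodesics is an ultralimit of geodesics. The map $r\mapsto(r(n))_n$ embeds the Tits cone isometrically as a convex subset of $X_\omega$. We write $|w|=d(0,w)$ for $w\in X_\omega$.

We use the following consequence of the CAT(0) inequality. Let $D=d(x,y)$, and let $x_t\in[x,y]$ be at distance $t$ from $x$. Then
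\begin{equation}\label{eq:cat}
d(x,z)\leq t+e\ \text{ and }\ d(z,y)\leq D-t+e\quad\Longrightarrow\quad d(z,x_t)\leq\sqrt{e(D+e)}.
\end{equation}

\subsection{Tools from mapping class groups}
Choose for each $x\in X$ a Bers pants decomposition containing its nodes. For each domain $Y$, choose a vertex $\pi_Y(x)\in\CC(Y)$ in the subsurface projection of this decomposition. Similarly choose $\pi_Y(\sigma)$ for each multicurve $\sigma$ which cuts $Y$. We write $d_Y$ for the distance between projections, and often omit $\pi_Y$. Through Brock's quasi-isometry \cite{brock}, the standard properties of subsurface projections take the following form.

\begin{thm}[\cite{behrstock,bhs1,behrstockminsky,mm2}]\label{thm:projections} There is $B\geq1$ such that the following hold for all $x,y\in X$ and all domains.
\begin{enumerate}
\item[P1:] $d_Y(x,y)\leq Bd(x,y)+B$. Suppose $x\in X_\sigma$. If $\sigma$ cuts $Y$, then $d_Y(x,\sigma)\leq B$. If $Y$ lies in a component $V$ of $S\setminus\sigma$, then $\pi_Y(x)$ is within $B$ of the projection of the $X(V)$--coordinate of $x$.
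\item[P2:] \emph{(Behrstock inequality)} If $Y$ and $Z$ overlap, then
$$\min\{d_Y(x,\partial Z),d_Z(x,\partial Y)\}\leq B.$$
\item[P3:] \emph{(Bounded geodesic image)} If $Y\subsetneq V$ and some geodesic of $\CC(V)$ from $x$ to $y$ misses $N_B(\partial Y)$, then $d_Y(x,y)\leq B$. Here $x$ and $y$ may also be curves in $V$.
\item[P4:] \emph{(Large links)} For each $V$ there are at most $Bd_V(x,y)+B$ domains properly contained in $V$ such that every $Y\subsetneq V$ with $d_Y(x,y)>B$ lies in one of them.
\item[P5:] For every $M$ there is $R$ with the following two properties. If $d_Y(x,y)\leq M$ for all $Y$, then $d(x,y)\leq R$. If $d_Y(x,\sigma)\leq M$ for all $Y$ cut by $\sigma$, then $d(x,X_\sigma)\leq R$.
\end{enumerate}
\end{thm}

\begin{defn}[Betweenness] A point $z$ is \emph{$K$--between} $x$ and $y$ if
$$d_Y(x,z)+d_Y(z,y)\leq d_Y(x,y)+K\quad\text{for every domain }Y.$$
A geodesic $\gamma$ is \emph{$K$--monotone} if $\gamma(t')$ is $K$--between $\gamma(t)$ and $\gamma(t'')$ whenever $t\leq t'\leq t''$.
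\end{defn}

Any three points have a \emph{coarse median} $\mu(x,y,z)\in X$, whose projection to each $\CC(Y)$ is within $O(1)$ of the three sides of the projected triangle. The map $\mu$ is coarsely Lipschitz \cite{centroids,bowditchwp}. By [P5], if $z$ is $K$--between $x$ and $y$, then $d(z,\mu(x,y,z))$ is bounded in terms of $K$.

An \emph{ideal} of a finite poset $P$ is a downward closed subset. Ideals form a distributive lattice with metric $\#(I\triangle J)$ and median $(I\cap J)\cup(J\cap J')\cup(J'\cap I)$.

\begin{thm}[{\cite[Theorem 2.1]{bhs2}}; Cubical model]\label{thm:model} For all $x,y\in X$ there are a finite poset $P$, whose antichains have at most $\nu$ elements, and a map $\Phi$ from the ideals of $P$ to $X$ with the following properties. We have $\Phi(\emptyset)=x$ and $\Phi(P)=y$. The map $\Phi$ is a quasi-isometric embedding with uniform constants, and takes medians to within $O(1)$ of coarse medians. Any point $K$--between $x$ and $y$ is at a distance from the image of $\Phi$ which is bounded in terms of $K$.
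\end{thm}

In \cite{bhs2} the model is a CAT(0) cube complex of dimension at most $\nu$. We have replaced it by the interval between two vertices representing $x$ and $y$, so that $P$ is the poset of hyperplanes separating these vertices. Fix $K_1$ so large that $\mu(x,y,z)$ is $K_1$--between any two of $x,y,z$, and that in every model $\Phi(J)$ is $K_1$--between $\Phi(I)$ and $\Phi(J')$ whenever $I\subseteq J\subseteq J'$.

Lastly, we need Olshanskii's polygon lemma \cite[Lemma 10]{olshanskii}; see also \cite[Lemma 2.2]{cios}.

\begin{lem}\label{lem:polygon} Consider a geodesic $n$--gon in a $\delta$--hyperbolic space, and let $c\geq3\cdot10^4\delta$. Suppose a set of its sides has total length greater than $cn$, and greater than $10^3$ times the total length of the other sides. Then the set contains distinct sides $p,p'$ such that $p$ has a subsegment of length greater than $c/10^3$ whose endpoints are within $13\delta$ of $p'$.
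\end{lem}

\section{Geodesics and Subsurface Projections}\label{sec:monotone}

This section provides the control on single geodesics that is needed before two geodesics can be compared. Call a geodesic segment an \emph{$\epsilon$--piece} if it has length at most one or lies in $N_\epsilon(X_\alpha)$ for some curve $\alpha$. A $1$--piece is called a \emph{step}. By [P1], steps have diameter $O(1)$ in $\CC(S)$.

\begin{prop}\label{prop:monotone} There is $K_0$ such that every geodesic $[x,y]$ in $X$ is $K_0$--monotone and can be cut into at most $K_0(d_S(x,y)+1)$ steps.
\end{prop}

\subsection{Geodesics near strata and in the thick part}

\begin{lem}\label{lem:pieces} For all $R,\epsilon>0$ there is $n$ such that every geodesic segment in $N_R(X_\alpha)$ can be cut into at most $n$ $\epsilon$--pieces.
\end{lem}

\begin{proof}
By [W3] we may assume that $\epsilon\leq1/2$ is so small that $\ell_\alpha\leq1$ on $N_{2\epsilon}(X_\alpha)$, and we may choose $a\in(0,1)$ with $\{\ell_\alpha\leq a\}\subset N_\epsilon(X_\alpha)$, for all $\alpha$. We claim that there is $\eta>0$ with the following property: if some $\ell_\alpha$ takes its values along a geodesic in a subinterval of $[a,1]$ of length $\eta$, then the geodesic is an $\epsilon$--piece.

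Otherwise there are geodesics $\gamma_n$, none of them an $\epsilon$--piece, and curves $\alpha_n$ whose lengths on $\gamma_n$ converge uniformly to a constant in $[a,1]$. Given points $z_n\in\gamma_n$, we can pass to a subsequence and apply mapping classes so that $z_n\to z\in X$. Only finitely many curves have length at most two at $z$, so we may also assume $\alpha_n=\alpha$. Let $V$ be the component of the complement of the nodes of $z$ which contains $\alpha$. Make all these choices so that $\xi(V)$ is as large as possible.

Let $\mathcal B\subset\T(V)$ be a compact ball of radius less than $1/2$ about the $V$--coordinate of $z$. By strict convexity and compactness, $\ell_\alpha$ varies by at least some $\kappa>0$ on every radius of $\mathcal B$. If $V=S$, then subsegments of the $\gamma_n$ subconverge to a radius on which $\ell_\alpha$ is constant, which is impossible. So $\sigma=\partial V$ is nonempty.

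Fix a small $\theta\in(0,\epsilon)$. Since $\gamma_n$ is not an $\epsilon$--piece, for large $n$ it contains a point $z_n'$ with $d(z_n',X_\sigma)=\theta$. The geodesic from $z$ to the point of $X_\sigma$ nearest to $z_n'$ lies in $X_\sigma$ and stays within $\theta$ of $\gamma_n$. If $\theta$ is small and $n$ is large, then by [W3] $\ell_\alpha$ varies by less than $\kappa$ along it, so its $V$--coordinate stays in $\mathcal B$. Fix a finite set of curves which fills $V$ and includes $\alpha$. For small $\theta$, their lengths at $z_n'$ are bounded away from $0$ and $\infty$. By the collar lemma, curves whose lengths at $z_n'$ tend to zero eventually do not cut $V$. On the other hand, by [W3] and after passing to a subsequence, some curve of $\sigma$ has length bounded below at $z_n'$. Using $z_n'$ in place of $z_n$ therefore produces a component of larger complexity than $V$. This contradiction proves the claim.

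Since $\ell_\alpha$ is convex, the claim proves the lemma for $R=2\epsilon$. In general, move the endpoints of $\gamma\subset N_R(X_\alpha)$ into $X_\alpha$ in $m=\lceil R/\epsilon\rceil$ moves of length at most $\epsilon$. This gives geodesics $\gamma_0\subset X_\alpha,\gamma_1,\dots,\gamma_m=\gamma$, parametrized by $[0,1]$, with consecutive ones pointwise $\epsilon$--close. If $\gamma_j|_J$ is an $\epsilon$--piece, then $\gamma_{j+1}|_J$ has length at most two or lies in some $N_{2\epsilon}(X_\beta)$. So the number of pieces grows by a bounded factor at each move.
\end{proof}

The next lemma uses ruled triangles in the manner of \cite{bmm1}.

\begin{lem}\label{lem:thick} Let $\xi(S)\geq2$ and $0<\epsilon\leq1$. A $1$--separated set of $\epsilon$--thick points on a geodesic $[x,y]$ has at most $C(d_S(x,y)+1)$ elements, where $C$ depends only on $S$ and $\epsilon$.
\end{lem}

\begin{proof}
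First consider a geodesic triangle, and an $\eta$--separated set of $\eta$--thick points on one side, all at distance at least $\eta$ from the other two sides. We claim that the size of the set is bounded by some $N(\eta)$. After a small perturbation, and a small decrease in $\eta$, the triangle is nondegenerate and lies in $\T(S)$. Fill it with the geodesics from the opposite vertex. The resulting ruled triangle has geodesic sides, and its curvature is at most the ambient sectional curvature. By Gauss-Bonnet its total curvature is at least $-\pi$. The intrinsic half-discs of radius $\eta/2$ about our points are disjoint, have area at least $\pi\eta^2/8$, and lie in the $\eta/2$--thick part. There the curvature is bounded away from zero, by compactness. The claim follows.

Now let $p,q\in X_\alpha$ have nearest points $p',q'$ on $[x,y]$, and put $\eta=\epsilon/4$. Consider the given thick points which lie on $[p',q']$ at distance at least one from its ends. They are at distance at least one from $[p,p']$ and $[q,q']$, because nearest point projection is $1$--Lipschitz. They are at distance at least $\epsilon$ from $[p,q]\subset X_\alpha$. By the claim for the triangle $pp'q'$, all but $N(\eta)$ of them are within $\eta$ of $[p,q']$. Applying the claim to the nearby points of $[p,q']$, in the triangle $pq'q$, shows that there are at most $N(\eta)$ of these.

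Thus the projection of $X_\alpha$ to $[x,y]$ contains boundedly many of the given points. Let $\alpha_0,\dots,\alpha_m$ be a geodesic in $\CC(S)$ from $\pi_S(x)$ to $\pi_S(y)$. The union of the $X_{\alpha_i}$ is connected and comes within $O(1)$ of $x$ and $y$. Its projection therefore covers all of $[x,y]$ except two segments of length $O(1)$.
\end{proof}

\begin{lem}\label{lem:active} Put $D_0=2B+1$ and $D_1=2D_0+2B$. For every $K$ there is $R(K)$ such that the following hold for every domain $Y\neq S$.
\begin{enumerate}
\item If $z$ is $K$--between $x$ and $y$, and $d_Y(x,z),d_Y(z,y)\geq D_0$, then $z\in N_{R(K)}(X_{\partial Y})$.
\item A $K$--monotone geodesic of diameter at least $D_1$ in $\CC(Y)$ meets $N_{R(K)}(X_{\partial Y})$.
\end{enumerate}
\end{lem}

\begin{proof}
Part (2) follows from (1) and [P1]. For (1), by [P5] it suffices to bound $d_V(z,\partial Y)$ for each $V$ cut by $\partial Y$. Suppose $V$ overlaps $Y$ and $d_V(z,\partial Y)>B$. By [P2], $d_Y(z,\partial V)\leq B$, so $x$ and $y$ are both more than $B$ from $\partial V$ in $\CC(Y)$. By [P2] again, both are within $B$ of $\partial Y$ in $\CC(V)$, and betweenness gives $d_V(z,\partial Y)\leq3B+K$. Suppose instead that $Y\subsetneq V$. By [P3], the geodesics of $\CC(V)$ from $z$ to $x$ and to $y$ both pass within $B$ of $\partial Y$. Betweenness then gives $2d_V(z,\partial Y)\leq4B+K$.
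\end{proof}

\subsection{Proof of Proposition \ref{prop:monotone}}
We induct on complexity. If $\xi(S)=1$, then $S$ is the only domain and $\pi_S$ is a quasi-isometry, so the proposition follows from the Morse lemma. Assume that $\xi(S)\geq2$ and that the proposition holds in lower complexity.

\begin{lem}\label{lem:local} There are constants $R_1$ and $C_1\geq D_1$ such that the following hold for every geodesic segment $\gamma$.
\begin{enumerate}
\item If $Y\neq S$, then every step in $\gamma$ of diameter at least $D_1$ in $\CC(Y)$ meets the segment $I_Y=\gamma\cap N_{R_1}(X_{\partial Y})$.
\item If $\gamma$ can be cut into $k$ steps, then it is $C_1k$--monotone.
\end{enumerate}
\end{lem}

\begin{proof}
A geodesic in $N_R(X_\alpha)$ is pointwise $R$--close to a geodesic in $X_\alpha$, whose coordinates are geodesics. By [P1] and the inductive hypothesis, it is monotone with a constant depending only on $R$. So steps are uniformly monotone, and (1) follows from Lemma~\ref{lem:active}. The set $I_Y$ is a possibly empty segment by convexity, and it too is uniformly monotone. In (2), each component of $\gamma\setminus I_Y$ has diameter $O(k)$ in $\CC(Y)$ by (1), and $\gamma$ has diameter $O(k)$ in $\CC(S)$. This proves (2).
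\end{proof}

Cut a geodesic segment $\gamma$ into the least possible number of steps. By minimality, a subsegment which can be cut into $n$ steps contains at most $n$ steps of this subdivision. Group the steps into consecutive pairs, called \emph{blocks}, with possibly one step left over. No block is a step. A \emph{$k$--window} is a union of $k$ consecutive blocks. Call it \emph{good} if each of its blocks $J_i$ has a domain $Z_i\neq S$ in which the ends of $J_i$ are at distance at least $10C_1k$. We fix such domains. Subwindows of a good window are good. By Lemma~\ref{lem:local}(2), the ends $x',y'$ of a good $k$--window satisfy
\begin{equation}\label{eq:visible}
d_{Z_i}(x',y')\geq6C_1k>D_1\quad\text{for all }i.
\end{equation}

\begin{lem}\label{lem:windows} For every $D$ there is $k$, independent of $\gamma$, such that the ends of a good $k$--window are at distance at least $D$ in $\CC(S)$.
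\end{lem}

\begin{proof}
We prove the following by induction on $c$: given $\theta>0$, for all large $k$ and every good $k$--window, each domain $W\neq S$ of complexity at most $c$ contains $Z_i$ for fewer than $\theta k$ indices $i$. This is vacuous for $c=0$. Choose $h$ so that the statement holds for $h$--windows with $c-1$ and $\theta/(2BD_1+2B)$ in place of $c$ and $\theta$. Cut a good $k$--window into $h$--windows and fewer than $h$ remaining blocks.

Suppose the ends of one of these $h$--windows are at distance less than $D_1$ in $\CC(W)$. By \eqref{eq:visible}, none of its domains $Z_i$ equals $W$. By [P4], those contained in $W$ lie in at most $BD_1+B$ domains of smaller complexity, so they account for at most $\theta h/2$ indices. Every other $h$--window meets $N_{R(2C_1h)}(X_{\partial W})$, by Lemmas~\ref{lem:active} and~\ref{lem:local}. This neighborhood meets $\gamma$ in a segment, so Lemma~\ref{lem:pieces} and minimality bound the number of such windows in terms of $h$. In total, $Z_i\subseteq W$ for at most $\theta k/2+C(h)$ indices, which completes the induction.

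Now take $c=\xi(S)-1$ and $\theta=1/(BD+B)$. If the ends of a good $k$--window were at distance less than $D$ in $\CC(S)$, then by [P4] all its domains would lie in at most $1/\theta$ proper domains. For large $k$ this is impossible.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:monotone}]
Let $c\geq3\cdot10^4\delta$ be a large constant, and choose $k$ by Lemma~\ref{lem:windows} with $D=2c$. Cut $\gamma=[x,y]$ into $k$--windows and fewer than $2k$ remaining steps, and put $\ell=d_S(x,y)+1$. A window which is not good contains a block of bounded length, by [P5]. This block is not a step, so it contains a uniformly thick point by [W4]. Windows have length greater than one, so Lemma~\ref{lem:thick} shows that only $O(\ell)$ windows are not good.

The projections to $\CC(S)$ of $x$, $y$ and the ends of the windows are the vertices of a geodesic polygon. Each good window gives a side of length at least $2c$. The other sides number $O(\ell)$ and have total length $O(\ell)$. Suppose that the number of good windows exceeds a sufficiently large multiple of $\ell$. Then Lemma~\ref{lem:polygon} gives distinct good windows $w,w'$, with sides $p,p'$, and a subsegment $e\subset p$ of length greater than $c/10^3$ whose ends are within $13\delta$ of $p'$.

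In this paragraph the implicit constants do not depend on $c$ or $k$. For each block $J_i$ of $w$, the multicurve $\partial Z_i$ is within $B$ of $p$ and within $O(1)$ of $\pi_S(J_i)$, by \eqref{eq:visible} and [P3]. These multicurves therefore run from one end of $p$ to the other with gaps $O(1)$. One of them, say $\partial Z$, is within $O(1)$ of the midpoint of $e$. For large $c$, the two ends of $p$ can be joined to the two ends of $p'$ by paths which miss $N_B(\partial Z)$: follow $p$ to the nearer end of $e$, cross to $p'$, and follow $p'$ outward. Each path consists of three geodesics. By [P3], the ends of $w'$ are at distance at least $6C_1k-6B>2kD_1$ in $\CC(Z)$. So both $w$ and $w'$ meet $I_Z$, by Lemma~\ref{lem:local}(1). Since $I_Z$ is connected, it contains an end of $w$, which therefore projects within $O(1)$ of $\partial Z$ in $\CC(S)$. For large $c$ this is a contradiction. Hence $\gamma$ can be cut into $O(\ell)$ steps.

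Applying this to subsegments shows that the points of a minimal subdivision project to a uniform quasi-geodesic in $\CC(S)$. The Morse lemma gives the betweenness inequality for the domain $S$. Let $Y\neq S$. The part of the quasi-geodesic within a large fixed distance of $\partial Y$ is contained in $O(1)$ consecutive steps. By the Morse lemma and [P3], each remaining part of $\gamma$ has diameter at most $B$ in $\CC(Y)$. The inequality for $Y$ now follows from Lemma~\ref{lem:local}(2).
\end{proof}

\section{A Comparison Principle for Geodesics}\label{sec:hulls}

The cubical model distorts distances by a multiplicative factor, so it says nothing directly about angles or speeds. In this section we show that its lattice operations are nevertheless compatible with the actual Weil-Petersson distance up to additive error.

Fix $x,y\in X$ and a model $(P,\Phi)$ as in Theorem~\ref{thm:model}. For ideals $I,J$ write $d(I,J)=d(\Phi(I),\Phi(J))$, define $d_Y(I,J)$ similarly, and put $f_Y(I)=d_Y(x,\Phi(I))$. The image of $\Phi$ projects near a single geodesic of $\CC(Y)$. Hence, up to errors $O(1)$,
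\begin{equation}\label{eq:coordinates}
\begin{gathered}
d_Y(I,J)=|f_Y(I)-f_Y(J)|,\\
f_Y(I\cap J)=\min\{f_Y(I),f_Y(J)\},\qquad f_Y(I\cup J)=\max\{f_Y(I),f_Y(J)\}.
\end{gathered}
\end{equation}

\begin{lem}\label{lem:tracking} Let $I\subseteq J$ be ideals. Let $z_0,\dots,z_N$, with $N\geq1$, lie in order on a geodesic, with $z_0$ and $z_N$ within $O(1)$ of $\Phi(I)$ and $\Phi(J)$. Then there are ideals $I=G_0\subseteq\dots\subseteq G_N=J$ with $d(z_i,\Phi(G_i))=O(1)$.
\end{lem}

\begin{proof}
By Proposition~\ref{prop:monotone}, each $z_i$ is $O(1)$--between $x$ and $y$, so it is within $O(1)$ of some $\Phi(G_i')$. Take $G_0'=I$ and $G_N'=J$. For $i<j$, the point $z_i$ is also $O(1)$--between $x$ and $z_j$, so $\#(G_i'\setminus G_j')=O(1)$. Put $G_j=J\cap\bigcup_{i\leq j}G_i'$. By Dilworth's theorem $P$ is a union of $\nu$ chains, and the intersections of ideals with a chain are nested. Hence $\#(G_j\triangle G_j')=O(1)$.
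\end{proof}

\subsection{Right angles and obtuse angles}

\begin{lem}\label{lem:product} Let $M>2B$, and let $F\subset X$ be finite. Let $U_1,\dots,U_m$ be the components of the subsurface $U$ filled by the domains $Y$ such that $F$ has diameter at least $M$ in $\CC(Y)$. Then each $z\in F$ has coordinates $z^j\in X(U_j)$ such that, up to errors bounded in terms of $M$, we have $\pi_Y(z^j)=\pi_Y(z)$ for $Y\subseteq U_j$, and
$$d(z,w)=\big|\big(d(z^1,w^1),\dots,d(z^m,w^m)\big)\big|\quad\text{for }z,w\in F.$$
\end{lem}

\begin{proof}
Call the domains in the statement large. Let $V$ be a domain cut by $\partial U$. It does not lie in $U$, so it is neither large nor contained in a large domain. Nor is it disjoint from all large domains. Hence some large $Y$ overlaps $V$ or is properly contained in it. By [P2] or [P3] respectively, $\partial Y$ is within $B$ of a point of $\pi_V(F)$, or of a geodesic between two such points. Since $\pi_V(F)$ has diameter less than $M$ and $\partial Y$ does not cross $\partial U$, the distance $d_V(z,\partial U)$ is bounded for all $z\in F$. By [P5], $F$ is at bounded distance from $X_{\partial U}$. Project $F$ to this stratum and use [W2] and [P1]. In the factors other than the $X(U_j)$, the projection of $F$ has bounded diameter by [P5].
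\end{proof}

\begin{lem}\label{lem:disjoint} There is $M_0$ with the following property. If $f_Y(I)\geq f_Y(J)+M_0$ and $f_Z(J)\geq f_Z(I)+M_0$, then $Y$ and $Z$ are disjoint.
\end{lem}

\begin{proof}
Clearly $Y\neq Z$. By \eqref{eq:coordinates}, the ideals $I\cap J$, $I$, $J$, $I\cup J$ realize, up to $O(1)$, all four combinations of two distant positions in $\CC(Y)$ and two distant positions in $\CC(Z)$. If $Y$ and $Z$ overlap, one combination is far from both $\partial Z$ and $\partial Y$, contrary to [P2]. If $Y\subsetneq Z$, one of the positions in $\CC(Z)$ is far from $\partial Y$, and the two ideals with that position contradict [P3]. The case $Z\subsetneq Y$ is symmetric.
\end{proof}

\begin{prop}[Pythagorean theorem]\label{prop:pythagoras} For any ideals $I,J$, the six distances among $I\cap J$, $I$, $I\cup J$, $J$ agree up to $O(1)$ with those among the vertices, in cyclic order, of a possibly degenerate Euclidean rectangle.
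\end{prop}

\begin{proof}
Apply Lemma~\ref{lem:product} to the four points, with $M$ large. For each large domain $Y$, the difference $f_Y(I)-f_Y(J)$ has absolute value at least $M_0$. By Lemma~\ref{lem:disjoint}, it has the same sign for all large domains in a given $U_j$. Suppose the sign is positive. Then by \eqref{eq:coordinates} and [P5], the $U_j$--coordinates of $I$ and $I\cup J$ are $O(1)$ apart, and so are those of $J$ and $I\cap J$. If the sign is negative, the same holds with $I$ and $J$ exchanged. Grouping the factors by sign gives the two directions of the rectangle.
\end{proof}

If $A=J\setminus I$ for ideals $I\subseteq J$, put $\norm{A}=d(I,J)$. Up to $O(1)$ this depends only on $A$. Indeed, if also $A=J'\setminus I'$ with $I'\subseteq J'$, then Proposition~\ref{prop:pythagoras}, applied to $I$ and $J\cap J'$, gives $d(I,J)=d(I\cap I',J\cap J')+O(1)$, and the right side is symmetric.

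\begin{prop}[Obtuse angles]\label{prop:obtuse} If $I_0\subseteq I\subseteq I_1$ are ideals, then
$$d(I_0,I_1)\geq\big|\big(d(I_0,I),d(I,I_1)\big)\big|-O(1).$$
\end{prop}

\begin{proof}
Subdivide the geodesic from $\Phi(I_0)$ to $\Phi(I_1)$ into segments of length at most one. Let $I_0=G_0\subseteq\dots\subseteq G_N=I_1$ be given by Lemma~\ref{lem:tracking}. For a large constant $M$, let $U_t$ and $V_t$ be the subsurfaces filled, respectively, by
\begin{gather*}
\{Y\mid f_Y(I)\geq f_Y(G_s)+M\text{ for some }s\geq t\},\\
\{Y\mid f_Y(G_s)\geq f_Y(I)+M\text{ for some }s\leq t\}.
\end{gather*}
Since $f_Y(G_s)$ is increasing in $s$ up to $O(1)$, Lemma~\ref{lem:disjoint}, applied to $I$ and $G_t$, shows that $U_t$ and $V_t$ are disjoint. As $t$ grows, $U_t$ decreases and $V_t$ increases. So $\{0,\dots,N\}$ splits into at most $2\xi(S)+1$ intervals on which both are constant.

Let $[s,t]$ be such an interval, and put $I'=(I\cup G_s)\cap G_t$. By \eqref{eq:coordinates}, a domain in which $G_s$ and $I'$ are sufficiently far apart lies in $U_s=U_t$. A domain in which $I'$ and $G_t$ are sufficiently far apart lies in $V_t$. Apply Lemma~\ref{lem:product} to these three points, with a large threshold. Each factor lies in $U_t$ or in $V_t$, so by [P5] one of the pairs $(G_s,I')$ and $(I',G_t)$ has coordinates $O(1)$ apart in that factor. Therefore
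$$d(G_s,G_t)=\big|\big(\norm{I'\setminus G_s},\norm{G_t\setminus I'}\big)\big|+O(1).$$
Now $I'\setminus G_s=(G_t\cap I)\setminus(G_s\cap I)$ and $G_t\setminus I'=(G_t\cup I)\setminus(G_s\cup I)$. So the right side is, up to $O(1)$, the distance in the $\ell^2$ product $X\times X$ from $(G_s\cap I,G_s\cup I)$ to $(G_t\cap I,G_t\cup I)$. Sum over the boundedly many intervals, noting that $\#(G_{t+1}\setminus G_t)=O(1)$. The left sides add up to $d(I_0,I_1)+O(1)$. By the triangle inequality, the right sides add up to at least the distance from $(I_0,I)$ to $(I,I_1)$, less $O(1)$.
\end{proof}

\subsection{Exchanging parts of two geodesics}
In the calculus of variations, one compares two minimizers by passing to their maximum and minimum. The next lemma bounds the cost of doing so here.

\begin{lem}\label{lem:exchange} Let $I\subseteq J$ and $I'\subseteq J'$ be ideals. Put $A=J\setminus I$, $A'=J'\setminus I'$ and $m=\#(A\cap A')$. Then
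$$\big|\big(d(I\cap I',J\cap J'),\,d(I\cup I',J\cup J')\big)\big|\leq\big|\big(\norm{A},\norm{A'}\big)\big|+O(m+1).$$
\end{lem}

\begin{proof}
Put $A_-=A\cap I'$ and $A_+=A\setminus J'$, so that $A=A_-\sqcup(A\cap A')\sqcup A_+$. Symmetrically, put $A'_-=A'\cap I$ and $A'_+=A'\setminus J$. The ideals $J\cap I'$ and $I\cap J'$ have intersection $I\cap I'$ and union $(J\cap J')\setminus(A\cap A')$. The ideals $J\cup I'$ and $I\cup J'$ have intersection $I\cup I'\cup(A\cap A')$ and union $J\cup J'$. Proposition~\ref{prop:pythagoras}, applied to these two pairs, gives
\begin{align*}
d(I\cap I',J\cap J')&=\big|\big(\norm{A_-},\norm{A'_-}\big)\big|+O(m+1),\\
d(I\cup I',J\cup J')&=\big|\big(\norm{A_+},\norm{A'_+}\big)\big|+O(m+1).
\end{align*}
Proposition~\ref{prop:obtuse}, applied to $I\subseteq I\cup A_-\subseteq J$, gives $|(\norm{A_-},\norm{A_+})|\leq\norm{A}+O(m+1)$. The same holds for $A'$. Combining the four estimates proves the lemma.
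\end{proof}

Let $\mathbf o=(o,o)\in X\times X$, and define
$$\OO=\{(p,q)\in X\times X\mid p\text{ is $K_1$--between }o\text{ and }q\}.$$
A geodesic in $X\times X$ is a pair of constant speed geodesics of $X$ with a common parameter. So the following theorem compares two geodesics from $o$ at equal times.

\begin{thm}[Comparison principle]\label{thm:comparison} Let $w\in\OO$ and $0\leq t\leq d(\mathbf o,w)$. The point of $[\mathbf o,w]$ at distance $t$ from $\mathbf o$ is within $O(1+t^{5/6})$ of $\OO$.
\end{thm}

\begin{proof}
Write $w=(p,q)$ and $D=d(\mathbf o,w)$. Since $\mathbf o\in\OO$, we may assume that $t$, and hence $D$, exceeds a large constant.

\textbf{1. Every point of $[\mathbf o,w]$ is within $O(D^{5/6})$ of $\OO$.} Use the model for $x=o$ and $y=q$, so that $\#P=O(D)$. Let $N=\lceil D^{2/3}\rceil$ and $L=\lceil D^{1/3}\rceil$. Divide $[o,p]$ and $[o,q]$ into $N$ equal parts. Let $\emptyset=G_0\subseteq\dots\subseteq G_N$ and $\emptyset=G_0'\subseteq\dots\subseteq G_N'=P$ be the ideals given by Lemma~\ref{lem:tracking}. Extend both sequences to be constant for $i\leq0$ and for $i\geq N$. Put $A_i=G_i\setminus G_{i-1}$ and $A_i'=G_i'\setminus G_{i-1}'$. The sets $A_i\cap A'_{i+j}$ are pairwise disjoint, so there is a shift $j$ with $0\leq j<L$ and
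$$\sum_i\#(A_i\cap A'_{i+j})\leq\#P/L=O(D^{2/3}).$$
For $-j\leq i\leq N$, consider the points
$$z_i=\big(\Phi(G_i\cap G'_{i+j}),\,\Phi(G_i\cup G'_{i+j})\big)\in\OO.$$
We have $z_{-j}=\mathbf o$, $d(z_N,w)=O(1)$ and $d(z_{i-1},z_i)=O(D/N)$. Moreover $|(\norm{A_i},\norm{A'_{i+j}})|\leq D/N+O(1)$. So Lemma~\ref{lem:exchange} gives
$$\sum_i d(z_{i-1},z_i)\leq(N+L)\big(D/N+O(1)\big)+O(D^{2/3})=D+O(D^{2/3}).$$
Consequently, for each $s\in[0,D]$ there is an $i$ with $d(\mathbf o,z_i)\leq s+O(D^{2/3})$ and $d(z_i,w)\leq D-s+O(D^{2/3})$. Now apply \eqref{eq:cat} in the CAT(0) space $X\times X$.

\textbf{2. Descent through the scales.} Put $w_0=w$, and write $\rho_n=d(\mathbf o,w_n)$. As long as $\rho_n>3t$, use the first part to choose $w_{n+1}\in\OO$ within $O(\rho_n^{5/6})$ of the midpoint of $[\mathbf o,w_n]$. Then $\rho_n/3\leq\rho_{n+1}\leq2\rho_n/3$, so the process stops at some $w_m$ with $t\leq\rho_m\leq3t$. By convexity of the metric, the points at distance $t$ from $\mathbf o$ on $[\mathbf o,w_n]$ and on $[\mathbf o,w_{n+1}]$ are $O(t\rho_n^{-1/6})$ apart. These errors are dominated by a geometric series with sum $O(t^{5/6})$. Applying the first part to $w_m$ completes the proof.
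\end{proof}

\section{The Boundary at Infinity}\label{sec:elt}

\subsection{The lamination of a ray}\label{subsec:lamination}

\begin{prop}\label{prop:rays} Let $r$ be a nonconstant ray in $X$. There are pairwise disjoint domains $V_1,\dots,V_m$, with $m\geq1$, such that the following hold for $\sigma=\bigcup\partial V_i$.
\begin{enumerate}
\item $\pi_{V_i}(r(t))$ converges to some $\lambda_i\in\EL(V_i)$, and $r$ has bounded projection to every other domain.
\item $d(r(t),X_\sigma)\to0$.
\item $r$ is asymptotic to a ray in $X_\sigma$ whose nonconstant coordinates are exactly those in the factors $X(V_i)$.
\end{enumerate}
\end{prop}

\begin{proof}
If $r$ has unbounded projection to $\CC(S)$, this projection converges to a boundary point by monotonicity. All other projections are bounded by [P3], and we take $V_1=S$. This always happens when $\xi(S)=1$.

Otherwise fix a small $\epsilon>0$. By Proposition~\ref{prop:monotone} and Lemma~\ref{lem:pieces}, the segments $r([0,n])$ can be cut into a number of $\epsilon$--pieces bounded independently of $n$. Along a subsequence, one of these pieces has bounded initial time and terminal time tending to infinity. The corresponding curves have length at most one at a fixed point of $r$, so there are only finitely many. Hence a subray of $r$ lies in $N_\epsilon(X_{\alpha})$ for some $\alpha=\alpha(\epsilon)$. For small $\epsilon$ the curves $\alpha(\epsilon)$ do not cross each other, by the collar lemma. So they too are finite in number, and one of them satisfies $d(r(t),X_\alpha)\to0$.

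By convexity, for every $\epsilon>0$ some subray of $r$ is $\epsilon$--close to a ray in $X_\alpha$. Apply the proposition inductively to the nonconstant coordinates of that ray. By [P1] the resulting domains satisfy (1), so they do not depend on $\epsilon$. Statements (2) and (3) follow.
\end{proof}

We define $\lambda(r)=\lambda_1\cup\dots\cup\lambda_m$, and $\lambda(0)=\emptyset$. By (1) and [P1], $\lambda(r)$ depends only on the endpoint of $r$ in $\bX$. This defines the sets $\Pi(\lambda)$ of the introduction.

\begin{rem}
For an infinite ray in $\T(S)$, the ending lamination of \cite{bmm1} is the union of the curves whose lengths tend to zero and the supports of the projective limits of sequences of distinct Bers curves. Deleting its closed leaves gives $\lambda(r)$. Indeed, by (2), late Bers curves do not cross $\sigma$. Those in $V_i$ converge to $\lambda_i$ in $\CC(V_i)$, so their projective limits are supported on $\lambda_i$ \cite{klarreich}. By (2) and (3), for every $\epsilon$ a subray of $r$ is $\epsilon$--close to a ray in $X_\sigma$ which is constant outside the $V_i$. By [W3], only finitely many late Bers curves lie outside the $V_i$.
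\end{rem}

\begin{lem}\label{lem:segment} If $r''$ lies on the geodesic from $r$ to $r'$ in the Tits cone, then every component of $\lambda(r'')$ is a component of $\lambda(r)$ or of $\lambda(r')$.
\end{lem}

\begin{proof}
In $X_\omega$, the point $r''$ is represented by points $z_n\in[r(n),r'(n)]$. By convexity, the geodesics $[o,z_n]$ converge to $r''$ along $\omega$. By monotonicity and hyperbolicity, the projection of $[o,z_n]$ to any $\CC(Y)$ lies within $O(1)$ of $\pi_Y(r)\cup\pi_Y(r')$. The same is then true of $\pi_Y(r'')$, and the lemma follows from Proposition~\ref{prop:rays}(1).
\end{proof}

\subsection{The hull of a filling lamination and its asymptotic cone}
Until the end of Section~\ref{subsec:speeds} we fix $\lambda\in\EL(S)$. We say that $y\in X$ is close to $\lambda$ if $\pi_S(y)$ is close to $\lambda$ in $\CC(S)\cup\EL(S)$.

\begin{lem}\label{lem:switch} For every $K$ there is $K'$ with the following property. Let $d(o,z)\leq t$, and let $y,y'$ be sufficiently close to $\lambda$ in terms of $t$ and $K$. If $z$ is $K$--between $o$ and $y$, then it is $K'$--between $o$ and $y'$.
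\end{lem}

\begin{proof}
A geodesic from $y$ to $y'$ in $\CC(S)$ is far from a geodesic from $o$ to $z$. This gives the inequality for $S$, by hyperbolicity. For $Y\neq S$, [P3] shows that $d_Y(y,y')\leq B$ or $d_Y(o,z)\leq B$. Either gives the inequality for $Y$.
\end{proof}

Let $K_2$ be the constant $K'$ for $K=\max\{K_0,K_1\}$. Define the \emph{hull} $H$ to be the set of points which are $K_2$--between $o$ and all $y$ sufficiently close to $\lambda$. It contains every ray from $o$ with lamination $\lambda$. By Lemma~\ref{lem:switch}, given $t$, the model $\Phi$ for $o$ and a point sufficiently close to $\lambda$ has two properties. The part of $H$ in $N_t(o)$ lies within $O(1)$ of the image of $\Phi$, and the part of the image of $\Phi$ in $N_t(o)$ lies in $H$.

For $p,q\in H$, represent $p$ and $q$ by ideals in such a model, with $t$ large. Let $p\wedge q\in H$ and $p\vee q\in H$ be the images of their intersection and union. By \eqref{eq:coordinates} and [P5], these points are independent of all choices up to $O(1)$, and $p\wedge q$ is within $O(1)$ of $\mu(o,p,q)$. Both operations are coarsely Lipschitz, so they pass to the ultralimit $H_\omega\subset X_\omega$ of $H$.

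\begin{lem}\label{lem:lattice} $H_\omega$ is a distributive lattice with continuous operations and least element $0$. It has the following properties.
\begin{enumerate}
\item[L1:] If $p,q\in H_\omega$ and $z\in[p,q]$, then $z\in H_\omega$ and $p\wedge q\leq z\leq p\vee q$.
\item[L2:] The distances among $p\wedge q$, $p$, $p\vee q$, $q$ are those of a Euclidean rectangle.
\item[L3:] If $p\leq q$, then $|q|^2\geq|p|^2+d(p,q)^2$.
\item[L4:] Among any $\nu+1$ elements, one is less than or equal to the join of the others.
\end{enumerate}
\end{lem}

\begin{proof}
Finitely many points of $H$ can be represented in a single model, so the lattice identities hold in $H$ up to $O(1)$. By Proposition~\ref{prop:monotone}, a point $z$ on a geodesic between $p,q\in H$ is $O(1)$--between $o$ and all points close to $\lambda$, so it lies within $O(1)$ of $H$. Moreover $d_Y(o,z)$ lies between $d_Y(o,p)$ and $d_Y(o,q)$, up to $O(1)$. This gives [L1]. Properties [L2] and [L3] are the limits of Propositions~\ref{prop:pythagoras} and~\ref{prop:obtuse}. Finally, if none of $\nu+1$ ideals were contained in the union of the others, choosing from each an element lying in no other would give an antichain of size $\nu+1$. This gives [L4].
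\end{proof}

Let $\RR$ be the set of rays from $o$ which are constant or have lamination $\lambda$. It is the Euclidean cone over $\Pi(\lambda)$, and we regard it as a subset of $H_\omega$.

A ray from $o$ belongs to $\RR$ if and only if it stays at bounded distance from $H$. Indeed, $H$ has bounded projection to each $Y\neq S$ by [P3], and $\pi_S(H)$ lies near a quasi-geodesic ray to $\lambda$, so Proposition~\ref{prop:rays} applies. Convergence in the Tits cone implies pointwise convergence of rays, so $\RR$ is closed. It is convex by Lemma~\ref{lem:segment}. The next lemma substitutes for local compactness, which $X$ lacks.

\begin{lem}\label{lem:limits} Let $\gamma_n\co[0,t_n]\to X$ be geodesics from $o$ of bounded speed, with $t_n\to\infty$. Suppose that their endpoints lie within $O(1)$ of $H$, or that their endpoints converge to $\lambda$. Then along $\omega$ they converge to an element of $\RR$. In particular $\RR\neq\{0\}$.
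\end{lem}

\begin{proof}
In both cases, for each $s$ the point $\gamma_n(s)$ lies within $O(1)$ of $H$ for all large $n$. A bounded subset of $H$ lies within $O(1)$ of the image of one model, which is a finite set. Hence $\omega$--almost all the points $\gamma_n(s)$ lie in one set of diameter $O(1)$. By convexity, for $t<s$ almost all the points $\gamma_n(t)$ lie in a set of diameter $O(t/s)$. Since $s$ is arbitrary and $X$ is complete, $\lim_\omega\gamma_n(t)$ exists in $X$. The limit is a ray within $O(1)$ of $H$, and its speed is the limit of the speeds.
\end{proof}

\subsection{The lattice of rays}

\begin{thm}\label{thm:sublattice} $\RR$ is a sublattice of $H_\omega$. For $r,r'\in\RR$, we have $r\leq r'$ if and only if
\begin{equation}\label{eq:order}
\lim_{t\to\infty}\frac1t\,d\big(r(t),\mu(o,r(t),r'(t))\big)=0.
\end{equation}
In particular, $r\mapsto ar$ is a lattice automorphism of $\RR$ for every $a>0$.
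\end{thm}

\begin{proof}
Given $w=(w_n)\in H_\omega$, parametrize $[o,w_n]$ by $[0,n]$, and let $\Theta(w)\in\RR$ be the limit provided by Lemma~\ref{lem:limits}. By convexity it does not depend on the representative of $w$. We have $|\Theta(w)|=|w|$, and $\Theta$ is the identity on $\RR$. For proper CAT(0) spaces such retractions onto the Tits cone are standard; compare \cite{kentricks}. The point is that here $\Theta$ preserves order.

Let $v\leq w$ in $H_\omega$. Then $v$ is represented by $v_n'=\mu(o,v_n,w_n)$, and $(v_n',w_n)\in\OO$. Apply Theorem~\ref{thm:comparison} to these pairs at a fixed time $t$, and pass to the limit. We find that $(\Theta(v)(t),\Theta(w)(t))$ is within $C(1+t^{5/6})$ of $\OO$, where $C$ does not depend on $t$. Since $\mu$ is coarsely Lipschitz, the rays $\Theta(v)$ and $\Theta(w)$ satisfy \eqref{eq:order}. Condition \eqref{eq:order} clearly implies $r\leq r'$, so $\Theta(v)\leq\Theta(w)$. Taking $v,w\in\RR$ shows that the order on $\R R$ is exactly \eqref{eq:order}, which is invariant under scaling.

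Now let $r,r'\in\RR$ and $w=r\vee r'\in H_\omega$. Since $\Theta$ preserves order and fixes $r$ and $r'$, we have $w\leq\Theta(w)$. These points have the same norm, so $w=\Theta(w)\in\RR$ by [L3]. Likewise, if $w=r\wedge r'$, then $\Theta(w)\leq w$, and again $w=\Theta(w)$.
\end{proof}

By [L2] and [L3], any $r,r'\in\RR$ satisfy
$$d(r,r')^2=d(r\wedge r',r)^2+d(r\wedge r',r')^2\leq|r|^2+|r'|^2.$$
So they span a possibly degenerate flat sector of angle at most $\pi/2$, which lies in $\RR$. We write its points as $ar+br'$ with $a,b\geq0$. By [L1], $ar\leq r$ for $0\leq a\leq1$. We also have
\begin{equation}\label{eq:sum}
r\leq r+r'.
\end{equation}
To see this, note that $\{w\in\RR\mid w\geq r\}$ is closed, and is convex by [L1]. By [L2] and [L3], the distance from any $w\in\RR$ to this set is at most $d(w,w\vee r)=d(w\wedge r,r)\leq|r|$. Along the geodesic ray $b\mapsto r+br'$ the distance is therefore convex, bounded, and zero at $b=0$. So it vanishes identically.

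\subsection{Speed coordinates}\label{subsec:speeds}
We construct coordinates from lattice homomorphisms, in the spirit of Kakutani's representation theorem for vector lattices.

\begin{prop}\label{prop:coordinates} There are $1\leq k\leq\nu$, numbers $b_{ij}\geq0$, and an isometry $u$ from $\RR$ onto a cone
\begin{equation}\label{eq:cone}
\Sigma=\{u\in[0,\infty)^k\mid u_j\geq b_{ij}u_i\text{ for all }i\neq j\}
\end{equation}
with nonempty interior in $\R^k$. The map $u$ commutes with scaling and carries the order \eqref{eq:order} to the coordinatewise order.
\end{prop}

\begin{proof}
For $e\in\RR\setminus\{0\}$, put $\RR_e=\{r\in\RR\mid r\leq ae\text{ for some }a\}$. This is a convex sublattice, closed under scaling. A \emph{speed} on $\RR_e$ is a nonzero function $\chi\co\RR_e\to[0,\infty)$ such that
$$\chi(ar)=a\chi(r),\quad\chi(r\vee r')=\max\{\chi(r),\chi(r')\},\quad\chi(r\wedge r')=\min\{\chi(r),\chi(r')\}.$$

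\textbf{1. If $r,r'\in\RR_e$ and $r\not\leq r'$, then some speed has $\chi(r)>\chi(r')$.} The order is closed, so $(1-\epsilon)r\not\leq r'\vee\epsilon e$ for some $\epsilon\in(0,1)$. By the prime ideal theorem for distributive lattices, there is a lattice homomorphism $h\co\RR\to\{0,1\}$ with $h((1-\epsilon)r)=1$ and $h(r'\vee\epsilon e)=0$. Put
$$\chi(w)=\inf\{a>0\mid h(w/a)=0\}.$$
Since $h(w/a)$ is non-increasing in $a$, the function $\chi$ is a homogeneous lattice homomorphism. It is finite on $\RR_e$ because $\chi(e)\leq1/\epsilon$. Finally, $\chi(r')\leq1<1/(1-\epsilon)\leq\chi(r)$.

\textbf{2. Every speed satisfies $\chi(ar+br')=a\chi(r)+b\chi(r')$.} By [L1], the values of $\chi$ on a segment lie between its values at the ends. So if $\chi(r)=\chi(r')$, then $\chi$ is constant on $[r,r']$, and the formula follows from homogeneity. After rescaling, this covers the cases in which $\chi(r)$ and $\chi(r')$ are both positive or both zero. If $\chi(r')=0$, then \eqref{eq:sum} and [L1] give, for $0<s<1$,
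$$\chi(r)\leq\chi(r+r')\leq\max\{\chi(r/(1-s)),\chi(r'/s)\}=\chi(r)/(1-s).$$
Letting $s\to0$ settles the remaining case. In particular, speeds are affine along geodesics.

\textbf{3. There are at most $\nu$ speeds up to scale.} Let $\chi_1,\dots,\chi_m$ be pairwise non-proportional speeds. The image $\Sigma$ of $(\chi_1,\dots,\chi_m)$ is a convex cone and a sublattice of $\R^m$. Let $L$ be its linear span, and let $c$ be a point of its relative interior. For small $v,v'\in L$, the points $c+v$ and $c+v'$ lie in $\Sigma$, and hence so do $c+(v\vee v')$ and $c+(v\wedge v')$. Thus $L$ is a sublattice of $\R^m$. For $j\neq i$ there is $v^{ij}\in L$ with $i$th coordinate $1$ and $j$th coordinate $0$. The vector $0\vee\bigwedge_{j\neq i}v^{ij}\in L$ is the standard basis vector $\mathbf e_i$. So $L=\R^m$, as is also clear when $m=1$, and $\Sigma$ has nonempty interior. Choose elements of $\RR_e$ with images $c+\epsilon\mathbf e_1,\dots,c+\epsilon\mathbf e_m$. None of them lies below the join of the others, so $m\leq\nu$ by [L4].

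\textbf{4. Suitably scaled speeds are isometric coordinates on $\RR_e$.} Let $\chi_1,\dots,\chi_k$ represent all the speeds up to scale. By the preceding parts, $u=(\chi_1,\dots,\chi_k)$ is a lattice isomorphism of $\RR_e$ onto a convex cone $\Sigma$ with nonempty interior. Transport the metric $d$ to $\Sigma$. Then affinely parametrized segments are constant speed geodesics. For an interior point $c$, let $w_i(c)>0$ be the metric speed of $t\mapsto c+t\mathbf e_i$. This is constant along that line. It is also locally constant in the other coordinate directions, because opposite sides of a coordinate rectangle have equal length by [L2]. So $w_i$ is constant, and after rescaling $\chi_i$ it equals one.

By [L2] and induction on the number of coordinates in which two points differ, $d$ is the Euclidean metric on every coordinate box in the interior of $\Sigma$. Since segments are geodesics, $d$ is Euclidean on the whole interior. Approaching boundary points along segments from an interior point shows that it is Euclidean on $\Sigma$.

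\textbf{5. Conclusion.} Choose $e$ so that $k$ is as large as possible. Given $r\in\RR$, put $e'=e\vee r$. If some speed on $\RR_{e'}$ vanished at $e$, it would vanish on $\RR_e$, and $\RR_e$ would have smaller dimension than $\RR_{e'}$. So all the coordinates of $\RR_{e'}$ are positive at $e$, and $r\leq ae$ for some $a$. Therefore $\RR=\RR_e$. Since $\RR$ is complete, $\Sigma$ is closed.

Put $b_{ij}=\inf\{v_j\mid v\in\Sigma,\ v_i=1\}$ and $b_i=(b_{i1},\dots,b_{ik})$, so that $b_{ii}=1$. Every point of $\Sigma$ satisfies the inequalities in \eqref{eq:cone}. The vector $b_i$ is a limit of meets of $k$ points of $\Sigma$, so it lies in $\Sigma$. Any $v\geq0$ which satisfies the inequalities equals $\bigvee_iv_ib_i$, and so lies in $\Sigma$ as well.
\end{proof}

\subsection{The ending lamination theorem and the Tits boundary}

\begin{thm}\label{thm:main} For every irrational lamination $\lambda$ on $S$ there are an integer $k$ with $1\leq k\leq\nu(S)$ and numbers $b_{ij}\geq0$ such that $\Pi(\lambda)$, with the Tits metric, is isometric to the polytope \eqref{eq:polytope}, and this polytope has dimension $k-1$.
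\end{thm}

\begin{proof}
Let $\lambda=\lambda_1\cup\dots\cup\lambda_m$ with $\lambda_i\in\EL(V_i)$, and put $\sigma=\bigcup\partial V_i$. By Proposition~\ref{prop:rays}(3), each point of $\Pi(\lambda)$ is represented by a ray in a stratum whose nonconstant coordinates lie in some of the factors $X(V_i)$ and have laminations $\lambda_i$. Changing its constant coordinates, we may take the ray to lie in $X_\sigma$. Conversely, every such ray represents a point of $\Pi(\lambda)$. By [W2], the cone over $\Pi(\lambda)$ is therefore the $\ell^2$ product of the cones $\RR$ associated to the pairs $(V_i,\lambda_i)$. Apply Proposition~\ref{prop:coordinates} to each factor. A product of cones of the form \eqref{eq:cone} has the same form, with $b_{ij}=0$ for indices from different factors, and $\sum\nu(V_i)\leq\nu(S)$. Passing to unit vectors proves the theorem.
\end{proof}

\begin{thm}\label{thm:tits} The polytopes $\Pi(\lambda)$ cover $\bX$. If $\lambda$ has components $\lambda_1,\dots,\lambda_m$, then $\Pi(\lambda)$ is the spherical join $\Pi(\lambda_1)*\dots*\Pi(\lambda_m)$. Two polytopes meet in the face corresponding to the common components of their laminations, and the Tits metric is the path metric of the resulting piecewise spherical complex.
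\end{thm}

\begin{proof}
The covering statement is Proposition~\ref{prop:rays}, and the join decomposition was obtained in the previous proof. The description of intersections then follows from the definition of $\Pi(\lambda)$. The Tits distance is the infimum of the lengths of finite concatenations of Tits geodesics of length less than $\pi$. By Lemma~\ref{lem:segment}, each such geodesic lies in finitely many polytopes. These are closed and convex, so the geodesic is a finite concatenation of segments, each contained in one polytope.
\end{proof}

Recall from \cite{sultan} that the vertices of $\mathbb S(S)$ are the multicurves with at least two domains among their complementary components. Two vertices are adjacent if some domain is cut by neither.

\begin{cor}\label{cor:components} The Tits components of $\bX$ are the polytopes $\Pi(\lambda)$ for which $\lambda$ fills a nonseparating subsurface, together with one further component for each connected component of $\mathbb S(S)$.
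\end{cor}

\begin{proof}
By Theorem~\ref{thm:tits}, Tits components correspond to components of the graph of minimal irrational laminations, in which two are adjacent if they fill disjoint domains. A lamination filling a nonseparating domain is an isolated vertex. Two laminations filling the same separating domain have a common neighbor. So the remaining components are those of the disjointness graph $\mathcal G$ of separating domains. The map $V\mapsto\partial V$ takes connected subsets of $\mathcal G$ to connected subsets of $\mathbb S(S)$. Conversely, the domains not cut by a given vertex of $\mathbb S(S)$ all lie in one component of $\mathcal G$, and adjacent vertices give the same component. These two maps on components are mutually inverse.
\end{proof}

\begin{cor}\label{cor:proper} Give $\{\zeta\in\bX\mid\lambda(\zeta)\in\EL(S)\}$ the cone topology. Then $\zeta\mapsto\lambda(\zeta)$ is a continuous proper surjection onto $\EL(S)$, and its fibers are the polytopes $\Pi(\lambda)$.
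\end{cor}

\begin{proof}
Surjectivity is part of Lemma~\ref{lem:limits}. Let $r_n$ and $r$ be unit speed rays from $o$ with filling laminations. If $r_n\to r$, their projections to $\CC(S)$ stay together for longer and longer distances, so $\lambda(r_n)\to\lambda(r)$ by monotonicity. Conversely, if $\lambda(r_n)\to\lambda$, choose $t_n\to\infty$ so that $r_n(t_n)$ converges to $\lambda$. By Lemma~\ref{lem:limits}, a subsequence of the $r_n$ converges to a ray with lamination $\lambda$.
\end{proof}

\section{Realizing the Polytopes}\label{sec:examples}

\begin{thm}\label{thm:realization} Let $k\geq2$. Every $(k-1)$--dimensional polytope of the form \eqref{eq:polytope} is isometric to $\Pi(\lambda)$ for some minimal filling lamination $\lambda$ on $S_{k,1}$.
\end{thm}

Fix a cone $\Sigma$ as in \eqref{eq:cone} with nonempty interior, and let $S=S_{k,1}$. We build a chain of boxes in $\R^k$ whose reentrant corners impose the inequalities of $\Sigma$, and then realize the boxes as flat pieces of strata. In this section, implicit constants may depend on the choices made in the construction, but not on the indices $m,n$.

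\subsection{A chain of flat boxes}
Choose a periodic sequence $(i_n)_{n\geq1}$ in $\{1,\dots,k\}$ which takes every value and has $i_n\neq i_{n+1}$, together with a periodic set $E\subset\N$ containing no two consecutive integers. Arrange that the pairs $(i_{n+1},i_n)$ with $n\in E$ are exactly the pairs $(i,j)$ with $i\neq j$ and $b_{ij}>0$. Given $\tau>0$, choose positive integer multiples $s_n$ of $\tau$ such that $s_m\geq2s_n$ for $m\geq n+2$, and
$$\frac{s_n}{s_{n+1}}-b_{i_{n+1}i_n}\to0\quad(n\in E),\qquad\qquad\frac{s_n}{s_{n+1}}\to0\quad(n\notin E).$$
For $n\geq0$, define a box $\Omega_n\subset\R^k$ as follows. The lower bound on $u_i$ is $s_m$ for the last $m\leq n$ with $i_m=i$, or $0$ if there is none. The upper bound is $s_m$ for the first $m>n$ with $i_m=i$. Let $c_n$ be the lowest corner of $\Omega_n$, and put $\Omega=\bigcup\Omega_n$. The boxes $\Omega_{n-1}$ and $\Omega_n$ share the face on which $u_{i_n}=s_n$.

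Let $Z_1,\dots,Z_k\subset S$ be disjoint one-holed tori. Put $\sigma=\bigcup\partial Z_i$ and $W_i=S\setminus\bigcup_{j\neq i}Z_j$. Let $f_i$ be a copy, supported on $Z_i$, of a fixed pseudo-Anosov map of the one-holed torus. It translates a unit speed axis $a_i\co\R\to\T(Z_i)$ \cite{dw}, and we take $\tau$ to be its translation length. Let $g_i$ be supported on $W_i$, with $d_{W_i}(\partial Z_i,g_i\partial Z_i)\geq L$. Here $L$ is large compared with $B$, $\delta$ and $K_0$. Let $A\co\R^k\to X_\sigma$ be the isometric embedding with coordinates $a_i(u_i)$ in the tori and a fixed coordinate in the rest of the surface. Put $\phi_0=1$ and
$$\phi_n=\phi_{n-1}\,f_{i_n}^{|c_n-c_{n-1}|/\tau}\,g_{i_n},\qquad F_n(u)=\phi_nA(u-c_n),\qquad x_n=F_n(c_n).$$
Each $F_n$ embeds $\Omega_n$ isometrically in $X$. On $\Omega_{n-1}\cap\Omega_n$ we have $F_{n-1}(u)=\phi_ng_{i_n}^{-1}A(u-c_n)$. There the $i_n$th coordinate of $u-c_n$ vanishes, and $g_{i_n}$ acts trivially on the other tori. So $F_{n-1}$ and $F_n$ are $O(1)$ apart on this face. Define $F\co\Omega\to X$ by using at each point the first box which contains it, and take $o=x_0$.

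Put $V_n=\phi_nW_{i_n}=\phi_{n-1}W_{i_n}$, $\alpha_n=\phi_{n-1}\partial Z_{i_n}$ and $\beta_n=\phi_n\partial Z_{i_n}$. Then $d_{V_n}(\alpha_n,\beta_n)\geq L$. The domains $V_n$ and $V_{n+1}$ overlap, with $\pi_{V_n}(\partial V_{n+1})=\beta_n$ and $\pi_{V_{n+1}}(\partial V_n)=\alpha_{n+1}$. Both $\beta_m$ and $\alpha_{m+1}$ belong to $\phi_m\sigma$. So [P1], [P2] and induction on $|n-m|$ show that every $p\in X_{\phi_m\sigma}$ satisfies
\begin{equation}\label{eq:pingpong}
d_{V_n}(p,\alpha_n)\leq B\ \text{ for }n>m,\qquad d_{V_n}(p,\beta_n)\leq B\ \text{ for }n\leq m.
\end{equation}

\begin{lem} The points $x_n$ project to a quasi-geodesic ray in $\CC(S)$.
\end{lem}

\begin{proof}
Consecutive multicurves $\phi_n\sigma$ share a curve, which gives the upper bound on distances. Suppose that a curve $v$ cuts neither $V_n$ nor $V_{n'}$, where $n<n'$. Then $v$ crosses neither $\phi_n\sigma$ nor $\phi_{n'}\sigma$, and it lies, possibly as the boundary, in a torus $\phi_nZ_j$ with $j\neq i_n$. Let $n''$ be the first index after $n$ with $i_{n''}=j$. Then $\phi_{n''-1}Z_j=\phi_nZ_j$, so $v$ cuts $V_{n''}$. If $n''\leq n'$, then \eqref{eq:pingpong} would place $v$ near both $\alpha_{n''}$ and $\beta_{n''}$. So $n'-n$ is less than the period of $(i_n)$. It follows that a proper domain contains $V_n$ for boundedly many $n$. By \eqref{eq:pingpong}, $d_{V_n}(x_m,x_{m'})>B$ for $m<n\leq m'$. Hence [P4] gives $m'-m=O(d_S(x_m,x_{m'})+1)$.
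\end{proof}

Let $\lambda\in\EL(S)$ be the limit of this quasi-geodesic, and let $\RR$ be its cone of rays.

\begin{lem}\label{lem:faces} Let $p\in F_m(\Omega_m)$ with $m<n$. Let $q$ either lie in $F_{m'}(\Omega_{m'})$ with $m'\geq n$, or be sufficiently close to $\lambda$ in terms of $n$. Then $[p,q]$ passes within $O(1)$ of $F_n(\Omega_{n-1}\cap\Omega_n)$.
\end{lem}

\begin{proof}
We use only the projections of $q$ to $V_n$ and to the tori $\phi_nZ_j$. In the second case these agree, by [P3], with those of $x_{m'}$ for large $m'$ up to $B$. So it suffices to give the argument in the first case.

By \eqref{eq:pingpong}, there is $z\in[p,q]$ at distance at least $L/3$ from both $\alpha_n$ and $\beta_n$ in $\CC(V_n)$. By Lemma~\ref{lem:active}, $z$ is within $O(1)$ of
$$X_{\partial V_n}=X(V_n)\times\prod_{j\neq i_n}X(\phi_nZ_j).$$
The set $F_n(\Omega_{n-1}\cap\Omega_n)$ is the product of the $V_n$--coordinate of $x_n$ with one geodesic segment in each torus factor. We treat the factors separately.

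In $\CC(V_n)$, monotonicity places $z$ near a geodesic from $\alpha_n$ to $\beta_n$. Both curves have bounded intersection number with the Bers decomposition of $x_n$, so $d_{V_n}(z,x_n)=O(1)$. Let $Y\subsetneq V_n$. If $d_{V_n}(z,\partial Y)\leq L/6$, then by [P3] the points $p$ and $q$ project near $\alpha_n$ and $\beta_n$ in $\CC(Y)$, and $z$ lies between them. Otherwise $\partial Y$ is far from a geodesic joining $z$ to one of these two curves, and $z$ projects near that curve. In both cases $d_Y(z,x_n)=O(1)$. By [P5], the $V_n$--coordinates of $z$ and $x_n$ are $O(1)$ apart.

Now let $Y=\phi_nZ_j$ with $j\neq i_n$. Let $n_1<n<n_2$ be the nearest indices at which the sequence $(i_n)$ takes the value $j$, with $n_1=0$ if there is no earlier one. A point of $F_l(\Omega_l)$ with $n_1\leq l<n_2$ has its $Y$--coordinate on the segment in question. If $l\geq n_2$, then $\partial Y=\alpha_{n_2}$, so by \eqref{eq:pingpong} and [P3] such a point projects near $\beta_{n_2}$ in $\CC(Y)$. That is, it projects near the final point of the segment. Symmetrically, if $l<n_1$ it projects near the initial point. Thus $p$ and $q$, and by monotonicity also $z$, project near the segment. Since $Y$ has complexity one, $X(Y)\to\CC(Y)$ is a quasi-isometry, and the lemma follows.
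\end{proof}

\subsection{The rays in the chain}

\begin{proof}[Proof of Theorem \ref{thm:realization}]
By Lemma~\ref{lem:faces}, a nonconstant ray in $\RR$ passes near the image of every common face of consecutive boxes. Each $F_n(\Omega_n)$ is convex, so the whole ray stays within $O(1)$ of $F(\Omega)$.

Next we estimate distances. Points of $\Omega_n$ have norm at least $s_n$, so the part of $\Omega$ of norm at most $t$ meets $O(\log t)$ boxes, for $t\geq2$. For $u,v$ in this part,
\begin{equation}\label{eq:distance}
|u-v|-O(\log t)\leq d(F(u),F(v))\leq\sqrt k\,|u-v|+O(\log t).
\end{equation}
The lower bound follows by applying Lemma~\ref{lem:faces} to one face at a time. For the upper bound, start from the point in the earlier box, raise one coordinate at a time to cross the successive faces, and finish with a segment. Every coordinate is monotone along this path, so its length is at most $\sqrt k\,|u-v|$.

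Let $u$ be an interior point of $\Sigma$. By the choice of the $s_n$, the times $t_n=s_n/u_{i_n}$ are eventually increasing. So for large $n$ we have $tu\in\Omega_n$ whenever $t_n\leq t\leq t_{n+1}$. Following this straight line gives a better upper bound, and we obtain
$$d(F(su),F(tu))=(t-s)|u|+O(\log t)$$
for all large $s\leq t$, and also for $s=0$. By \eqref{eq:cat}, for $t/2\leq s\leq t$ the point $F(su)$ is within $O(\sqrt{t\log t})$ of the corresponding point of $[o,F(tu)]$. The relative errors are summable over $t=2^j$. So the geodesics $[o,F(2^ju)]$ converge to a ray $r_u$ of speed $|u|$ with $d(r_u(t),F(tu))/t\to0$. By Lemma~\ref{lem:limits}, $r_u\in\RR$.

Given any sequence $\rho_l\to\infty$, define $\iota\co\RR\to[0,\infty)^k$ by $\iota(r)=\lim_\omega v^l/\rho_l$, where $v^l\in\Omega$ and $d(F(v^l),r(\rho_l))=O(1)$. By \eqref{eq:distance}, this map is well defined and bi-Lipschitz, and $\iota(r_u)=u$.

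First let the $\rho_l$ run through the numbers $\sqrt{s_ns_{n+1}}$ with $n\notin E$. After rescaling, the corresponding boxes $\Omega_n$ converge to the whole orthant. Each $F_n$ is isometric, so in this case $\iota$ is an isometric embedding. Use it to identify $\RR$ with a closed convex subset of the orthant. This subset contains the interior of $\Sigma$, and hence $\Sigma$.

Suppose that $\RR\neq\Sigma$. A segment from the interior of $\Sigma$ to a point of $\RR\setminus\Sigma$ crosses $\partial\Sigma$ at an interior point $v$ of $\RR$. All coordinates of $v$ are positive, so $v_j=b_{ij}v_i$ for some $i\neq j$ with $b_{ij}>0$. Let $\iota'$ be the map defined by the scales $s_{n+1}/v_i$, where $n\in E$ and $(i_{n+1},i_n)=(i,j)$. For such $n$, every $u\in\Omega$ satisfies $u_i\leq s_{n+1}$ or $u_j\geq s_n$. So the image of $\iota'$ lies in
$$\{u\mid u_i\leq v_i\}\cup\{u\mid u_j\geq v_j\},$$
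which is not a neighborhood of $v$. But $\iota'$ is continuous and injective, and it is the identity on $\Sigma$, so it fixes $v$. This contradicts invariance of domain. Hence $\RR=\Sigma$, and $\Pi(\lambda)$ is the required polytope.
\end{proof}

\end{document}
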